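\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\mathrm{spt}}

\begin{document}

\title[Projections along non-flat fractal families]{On Marstrand's theorem along non-flat fractal families of projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marstrand's theorem describes the projections of an arbitrary Borel set in Lebesgue almost every direction. We show that Lebesgue measure can be replaced by any uniformly non-flat measure, however small its dimension. This covers absolutely friendly measures on Grassmannians and, for projections onto lines, their images on non-degenerate curves and manifolds. Both the dimension formula and the positivity of measure hold, for linear and non-linear families, in every ambient dimension. As an application, a Borel set in $\R^d$ of dimension greater than $1$ has a pinned distance set of positive length with a pin in any prescribed diffuse set. In particular, for diffuse sets the threshold in Falconer's distance problem is $1$ in every dimension.
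\end{abstract}

\maketitle

\section{Introduction and Statements}

By a family of projections of a compact set $Z\subset\R^d$ we mean a collection of Lipschitz maps $\Pi_t:Z\to\R^k$, indexed by the points of an open set $\Omega\subset\R^p$. Let $\nu$ be a probability measure on $\Omega$. We say that \emph{Marstrand's theorem holds for $\nu$} if for every Borel set $E\subseteq Z$ and $\nu$-almost every $t$
\begin{equation}\label{edim}
\dim_H\Pi_tE=\min\{k,\dim_HE\},
\end{equation}
\begin{equation}\label{emeas}
\mathcal{L}^k(\Pi_tE)>0\quad\text{if }\dim_HE>k.
\end{equation}
Here $\dim_H$ is the Hausdorff dimension and $\mathcal L^k$ is the Lebesgue measure. The restricted projection problem asks which measures have this property.

For orthogonal projections and the invariant measure on the Grassmannian, \eqref{edim} and \eqref{emeas} are the theorems of Marstrand \cite{Mar} and Mattila \cite{Mat}. Peres and Schlag \cite{PS} treated non-linear transversal families. Already in the plane, the set of exceptional directions can have dimension arbitrarily close to $1$, see Kaufman and Mattila \cite{KM} and Falconer \cite{F82}. So an answer for singular measures has to involve their geometry.

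F\"assler and Orponen \cite{FO} conjectured that arc length on a non-degenerate curve of directions in $\R^3$ is such a measure. For projections onto lines, \eqref{edim} was proved by Pramanik, Yang and Zahl \cite{PYZ} and by Gan, Guth and Maldague \cite{GGM}, and \eqref{emeas} by Harris \cite{Ha}. Gan, Guo and Wang \cite{GGW} dealt with curves in $\R^d$, and Zahl \cite{Z} with non-linear families of higher order. In these theorems the parameter is distributed according to Lebesgue measure.

For fractal measures of small dimension, Orponen \cite{O} and Wu \cite{W} obtained planar results under regularity assumptions on the projected set. Very recently, Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} obtained fractal restricted projection theorems from their estimates for spread-out Furstenberg sets, with applications to uniformly perfect sets and planar self-affine measures. Theirs is the closest work to ours, and we claim no novelty for \eqref{edim} in the plane.

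In Diophantine approximation, the passage from smooth manifolds to fractals was made by Kleinbock, Lindenstrauss and Weiss \cite{KLW}, whose main examples are absolutely friendly measures and their images under non-degenerate maps. The aim of this paper is to prove Marstrand's theorem for these measures. We use a slightly more flexible class.

\begin{definition}\label{dnonflat}
A probability measure $\nu$ on $\R^p$ is \emph{uniformly non-flat} if it is the law of a random vector $\tau$ on a probability space $(\Sigma,\PP)$ with the following property. There are $c_0>0$ and a refining sequence of finite partitions $\cJ_0=\{\Sigma\},\cJ_1,\dots$ into sets of positive probability such that
\[
\mathrm{diam}\,\tau(J)\leq c_0^{-1}2^{-m}\quad\text{and}\quad\mathrm{Var}(v\cdot\tau\mid J)\geq c_04^{-m}
\]
for every $m\geq0$, every $J\in\cJ_m$ and every unit vector $v$.
\end{definition}

A non-empty compact set $F\subset\R^p$ is \emph{diffuse} \cite{BFKRW} if there is $c>0$ such that, for all $x\in F$ and $0<r\leq1$, the set $F\cap B(x,r)$ is not contained in the $cr$-neighbourhood of any affine hyperplane. On the line these are the uniformly perfect sets. Absolutely friendly measures are uniformly non-flat, as are self-similar measures not carried by a hyperplane, and every diffuse set carries a uniformly non-flat measure (Lemma~\ref{lexamples}).

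We write $f_z(t)=\Pi_t(z)$, and $D^i$ for the derivative of order $i$ with respect to $t$.

\begin{theorem}\label{tmain}
Let $\Omega\subset\R^p$ be bounded, open and convex, and let $\nu$ be a uniformly non-flat measure with $\spt\,\nu\subset\Omega$. Let $Z\subset\R^d$ be compact, let $k,\ell\geq1$ with $k=1$ or $\ell=1$, and let $f_z\in C^{\ell+1}(\Omega,\R^k)$ for $z\in Z$. Suppose that there is $A>0$ such that for all $z,w\in Z$ the function $g=f_z-f_w$ satisfies
\begin{enumerate}
\item $\|g\|_{C^{\ell+1}(\Omega)}\leq A|z-w|$,\label{c1}
\item $|z-w|\leq A\big(|g(t)|+\sum_{i=1}^{\ell}|D^i(v\cdot g)(t)|\big)$ for all $t\in\Omega$ and all unit vectors $v\in\R^k$.\label{c2}
\end{enumerate}
Then Marstrand's theorem holds for $\nu$.
\end{theorem}

For $\ell=1$, condition \eqref{c2} is the usual transversality. For $k=1$ it forbids tangencies of order $\ell$, as in \cite{Z}.

We give two applications. The first concerns orthogonal projections $P_V$. A smooth map $\gamma$ from an open subset of $\R^p$ to $S^{d-1}$ is \emph{non-degenerate} if at every point $\gamma$ and its partial derivatives of all orders span $\R^d$. For instance, this holds for an analytic map on a connected domain whose image spans $\R^d$.

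\begin{theorem}\label{tlinear}
Let $E\subseteq\R^d$ be a Borel set.
\begin{enumerate}
\item Let $\gamma$ be non-degenerate and let $\nu$ be a uniformly non-flat measure supported in its domain. Then \eqref{edim} and \eqref{emeas} hold, with $k=1$ and $\Pi_t(z)=\gamma(t)\cdot z$, for $\nu$-almost every $t$.
\item Let $1\leq k<d$, and for $t\in\R^{k\times(d-k)}$ let $V_t$ be the row space of the matrix $(I\,|\,t)$. If $\nu$ is uniformly non-flat on $\R^{k\times(d-k)}$, then \eqref{edim} and \eqref{emeas} hold, with $\Pi_t=P_{V_t}$, for $\nu$-almost every $t$.
\end{enumerate}
\end{theorem}

For example, if $E\subset\R^d$ has dimension greater than $1$, then the set $\{z_1+tz_2+\dots+t^{d-1}z_d:z\in E\}$ has positive length for almost every $t$ with respect to the middle-third Cantor measure. To our knowledge, Theorem~\ref{tlinear} is new for general fractal $\nu$ when $d\geq3$, and its positive measure assertion is new also when $d=2$.

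The second application concerns the pinned distance sets $D_x(E)=\{|x-z|:z\in E\}$. Falconer's conjecture, that a compact set of dimension greater than $d/2$ spans a set of distances of positive length, was recently proved in \cite{OA}, see also \cite{BIY}. The value $d/2$ is sharp for general sets \cite{F85}. On the other hand, B\'ar\'any \cite{B} showed that a homothetic self-similar set in $\R^3$ of dimension greater than $1$ has pinned distance sets of dimension $1$. We show that non-flatness of the set of pins is enough to bring the threshold down to $1$.

\begin{theorem}\label{tdistance}
Let $F\subset\R^d$ be a diffuse set. More generally, let $F=\gamma(F')$, where $F'\subset\R^p$ is diffuse and $\gamma$ is an analytic map, on a connected neighbourhood of $F'$, whose image lies in no affine hyperplane of $\R^d$. Then for every Borel set $E\subseteq\R^d$ there is $x\in F$ such that
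\[
\dim_HD_x(E)=\min\{1,\dim_HE\},
\]
and $\mathcal L^1(D_x(E))>0$ if $\dim_HE>1$. In particular, every diffuse set of dimension greater than $1$ spans a set of distances of positive length.
\end{theorem}

Our problem is partly motivated by the scheme of \cite{B}, which builds on Hochman and Shmerkin \cite{HS}. There a non-linear map is replaced at small scales by the linear projections along its gradient, and the distribution of the gradient is shown to avoid the exceptional directions. The dimension needed for this is recovered from the fibres of a projection, by Furstenberg's dimension conservation \cite{Fu}. We work directly with the map $(z,t)\mapsto f_z(t)$. Information lost by $\Pi_t$ is found in its fibres, and a small change of $t$ shifts the points of a fibre according to the gradient in $t$. In \cite{B} the exceptional directions are avoided by comparing dimensions. We use a Fourier estimate instead, and for this reason we need neither self-similarity nor a lower bound on the dimension of $\nu$.

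Two ideas are borrowed. Wu \cite{W}, following Hochman \cite{H}, turns the entropy of fibres into growth of the projection by perturbing the direction at a scale where fibre and projection are almost independent. Shmerkin \cite{Sh} obtains absolute continuity by combining full dimension with a small amount of Fourier decay. The proof below relies only on standard facts of probability, Fourier analysis and dimension theory.

\section{Preliminaries and non-flat measures}

This section contains the properties of non-flat measures that we need, and two inequalities for information. Logarithms are to base $2$, and $\widehat\sigma(\xi)=\int e^{-2\pi i\xi\cdot x}d\sigma(x)$. We write $X\lesssim Y$ if $X\leq CY$, where $C$ may depend on the fixed data and on the small parameters, but not on scales, atoms or cells. Dyadic cubes may have any side $2^j$, $j\in\mathbb Z$. We shall use the standard fact that, for a finite measure $\sigma$ on $\R^k$,
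\begin{equation}\label{eenergy}
\int_{|\xi|\leq2^{n+1}}|\widehat\sigma(\xi)|^2d\xi\ \approx\ 2^{kn}\sum_{Q}\sigma(Q)^2,
\end{equation}
where $Q$ runs over the dyadic cubes of side $2^{-n}$.

A compactly supported measure $\nu$ is \emph{absolutely friendly} if there are $C,a>0$ such that
\[
\nu(B(x,2r))\leq C\nu(B(x,r))\quad\text{and}\quad\nu(B(x,r)\cap L^{(\eps r)})\leq C\eps^a\nu(B(x,r))
\]
for all $x\in\spt\,\nu$, all small $r$, all $\eps>0$ and all affine hyperplanes $L$. Here $L^{(\delta)}$ is the $\delta$-neighbourhood of $L$.

\begin{lemma}\label{lexamples}
Absolutely friendly probability measures, and self-similar measures not carried by a hyperplane, are uniformly non-flat. Every diffuse set carries a uniformly non-flat measure.
\end{lemma}

\begin{proof}
In the first case we use Christ's nested cubes \cite{C} on $\spt\,\nu$. A cube at scale $r$ has diameter $\lesssim r$ and contains a relative ball of radius $\gtrsim r$. By doubling, this ball carries a fixed proportion of the mass of the cube. By the second condition, half of the mass of the ball lies at distance $\gtrsim r$ from any given hyperplane. This gives the variance bound.

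In the second case $\tau$ is the coding map, and $\cJ_m$ consists of the cylinders of the minimal words with contraction ratio at most $2^{-m}$. The conditional laws of $\tau$ are similar copies of $\nu$ with ratio $\approx2^{-m}$.

Let $F$ be diffuse, $x\in F$ and $r\leq1$. Choose successively $x_0=x,x_1,\dots,x_p\in F\cap B(x,r)$ with $x_i$ at distance at least $cr$ from a hyperplane through $x_0,\dots,x_{i-1}$. The simplex with these vertices has volume $\gtrsim r^p$, hence width $\gtrsim r$ in every direction. Start with $r=1$ and repeat the construction at each $x_i$ with radius $\vartheta r$, where $\vartheta$ is a small constant. Let $\tau$ be the limit point of a uniformly chosen branch. Given the first $j$ choices, $\tau$ lies in a set of diameter $\lesssim\vartheta^j$ and has variance $\gtrsim\vartheta^{2j}$ in every direction.
\end{proof}

For each atom $J\in\cJ_m$ we fix a point $t_J\in\tau(J)$. We denote by $\nu^J$ the law of $2^m(\tau-t_J)$ conditioned on $J$. Every $\nu^J$ is supported in $B(0,1/c_0)$ and is uniformly non-flat with the same constant $c_0$. So the next two lemmas apply to all of them, with uniform constants.

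The first is an $L^2$-flattening statement of the kind proved by Rossi and Shmerkin \cite{RS} on the line and by Khalil \cite{Kh} in $\R^p$. We give a direct proof in our setting.

\begin{lemma}\label{lflat}
For every $\eps\in(0,1)$ there are $\kappa,C>0$, depending only on $\eps,c_0,p$, with the following property. If $\nu$ is uniformly non-flat with constant $c_0$ and $T\geq1$, then the set
$\{\eta:|\eta|\leq T,\ |\widehat\nu(\eta)|>T^{-\kappa}\}$ meets at most $CT^{\eps}$ dyadic unit cubes.
\end{lemma}

\begin{proof}
Let $L\geq1$ be an integer. Let $S$ be the sum of $4^L$ independent random vectors, half of them copies of $\tau$ and half copies of $-\tau$. Its characteristic function is $|\widehat\nu|^{4^L}$. Let $\cF_j$ be generated by the $\cJ_j$-atoms of all the summands, and put $S_j=\EE[S\mid\cF_j]$. Conditioned on $\cF_j$, the vector $\zeta=2^j(S-S_j)$ is a sum of $4^L$ independent centred vectors $\zeta_i$. Each is bounded by $1/c_0$ and has variance at least $c_0$ in every direction.

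We claim that for such a sum and every $x\in\R^p$
\begin{equation}\label{elocal}
\EE e^{-|x+\zeta|}\leq C_12^{-pL}e^{-2^{-L}|x|},
\end{equation}
where $C_1$ does not depend on $L$. Choose a unit vector $v$ with $v\cdot x=|x|$. Then
\[
|x+\zeta|\geq\tfrac12|x+\zeta|+2^{-L}|x|+2^{-L}v\cdot\zeta.
\]
By Hoeffding's lemma, $\EE e^{-2^{-L}v\cdot\zeta}$ is bounded independently of $L$. Consider the probability measure with density proportional to $e^{-2^{-L}v\cdot\zeta}$. Under it the $\zeta_i$ are still independent, and their laws have changed by densities bounded above and below. Hence their variances are still bounded below, and their characteristic functions have modulus at most $e^{-c|\eta|^2}$ for $|\eta|\leq c$. By Esseen's concentration inequality, $\zeta$ now lies in any given unit cube with probability at most $C2^{-pL}$. Summing over unit cubes with the weight $e^{-|x+\zeta|/2}$ proves \eqref{elocal}.

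Put $Y_j=\exp(-2^{j-L}|S|)$. Since $\EE[|\zeta|\mid\cF_j]\leq2^L/c_0$, Jensen's inequality gives $\exp(-2^{j-L}|S_j|)\leq e^{1/c_0}\EE[Y_j\mid\cF_j]$. Together with \eqref{elocal} for $x=2^jS_j$, this yields
\[
\EE Y_{j+L}\leq C_1e^{1/c_0}2^{-pL}\,\EE Y_j.
\]
Fix $L$ so large that $C_1e^{1/c_0}\leq2^{\eps L/2}$. Iterating, we get $\PP(|S|\leq1/T)\lesssim T^{-p+\eps/2}$. Testing against a non-negative bump function with non-negative Fourier transform, we obtain
\[
\int_{|\eta|\leq2T}|\widehat\nu(\eta)|^{4^L}d\eta\lesssim T^p\,\PP(|S|\leq1/T)\lesssim T^{\eps/2}.
\]
The function $|\widehat\nu|$ is Lipschitz with a constant depending only on $c_0$. So a point where it exceeds $T^{-\kappa}$ is the centre of a ball of radius at most $1$ which contributes $\gtrsim T^{-\kappa(4^L+p)}$ to this integral. The lemma follows with $\kappa=\eps/(2(4^L+p))$.
\end{proof}

The second lemma is known for absolutely friendly measures \cite{KLW}. For a polynomial $R$ we let $\|R\|$ be the largest modulus of its coefficients.

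\begin{lemma}\label{lsublevel}
There are $c_1,C>0$, depending only on $\ell,c_0,p$, such that
\[
\nu\{u:|R(u)|\leq\delta\|R\|\}\leq C\delta^{c_1}
\]
for every $\delta\in(0,1)$, every non-zero polynomial $R$ of degree at most $\ell$, and every measure $\nu$ on $B(0,1/c_0)$ that is uniformly non-flat with constant $c_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lflat} with $\eps=1/2$, a slab of width $\delta$ with unit normal $v$ has measure
\begin{equation}\label{eslab}
\lesssim\delta\int_{|s|\leq1/\delta}|\widehat\nu(sv)|\,ds\lesssim\delta^{\kappa}+\delta^{1/2}.
\end{equation}
We argue by induction on the degree, the case of degree $0$ being trivial. Let $\|R\|=1$. If all non-constant coefficients are small enough, then $|R|\geq1/2$ on $B(0,1/c_0)$ and there is nothing to prove. Otherwise some partial derivative of $R$ has norm $\gtrsim1$. By induction, $|\nabla R|\geq\delta^{1/4}$ outside a set whose measure is bounded by a power of $\delta$.

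Take $j$ with $2^{-j}\approx\delta^{1/2}$, and let $J\in\cJ_j$ be such that $\tau(J)$ contains a point where $|\nabla R|\geq\delta^{1/4}$. On $\tau(J)$ the polynomial is within $O(\delta)$ of its linearisation at this point. Hence $\{|R|\leq\delta\}\cap\tau(J)$ lies in a slab of width $\lesssim\delta^{3/4}\approx\delta^{1/4}2^{-j}$. It remains to apply \eqref{eslab} to $\nu^J$ and to sum over $J$.
\end{proof}

Finally, let $\mu$ be a Borel probability measure on $Z$. For finite Borel partitions $\cA,\cB$ of $Z$, let $\cA(z)$ be the cell containing $z$, and put
\[
I(\cA)(z)=-\log\mu(\cA(z)),\qquad I(\cB\mid\cA)=I(\cA\vee\cB)-I(\cA)\geq0.
\]

\begin{lemma}\label{linfo}
Let $\lambda>0$. Each of the following holds outside a set of $\mu$-measure at most $2^{-\lambda}$.
\begin{enumerate}
\item $I(\cB\mid\cA)\leq\log M+\lambda$, provided that every cell of $\cA$ meets at most $M$ cells of $\cB$.
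\item $I(\cB\mid\cA\vee\cC)\leq I(\cB\mid\cA)+\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality fails on the cells $A\cap B$ of mass less than $2^{-\lambda}\mu(A)/M$. The second fails on the cells $A\cap B\cap C$ of mass less than $2^{-\lambda}\mu(A\cap B)\mu(A\cap C)/\mu(A)$. In both cases these bounds sum to at most $2^{-\lambda}$.
\end{proof}

\section{Fibres of non-linear projections}

The heart of the proof is the following phenomenon. If the fibres of $\Pi_t$ at some resolution carry a definite amount of information, then the next digits of $\Pi_t$ are almost uniformly distributed.

Throughout this section the assumptions of Theorem~\ref{tmain} are in force, and $\mu$ is an arbitrary Borel probability measure on $Z$. We subtract a fixed $f_{z_0}$ from all the $f_z$. This only translates each image, and it makes the $f_z$ bounded in $C^{\ell+1}$. Given a small $h>0$ and a large integer $N$, we set
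\[
n=\lfloor hN\rfloor,\qquad b=N-n,\qquad n'=(k+1)n.
\]

For $t\in\Omega$, let $\cX_j(t)$ be the partition of $Z$ according to the dyadic cube of side $2^{-j}$ containing $f_z(t)$. For $0\leq m\leq b$, let $\cC_m(t)$ be the partition according to the dyadic cubes of side $2^{im-b}$ containing $D^if_z(t)$, $0\leq i\leq\ell$. Roughly speaking, a cell of $\cC_m(t)$ consists of functions that agree up to $2^{-b}$ on $B(t,2^{-m})$. As $m$ decreases from $b$ to $0$, these partitions pass from the fibres of $\Pi_t$ to balls in $Z$. Unless stated otherwise, they are taken at the random parameter $t=\tau(\omega)$, so that their information is a function of $(z,\omega)\in Z\times\Sigma$. We write
\[
U(m)=I(\cX_N\mid\cC_m).
\]

\begin{theorem}\label{tfibre}
For every $\eps\in(0,1)$ and every sufficiently small $h>0$ there is $\eta>0$ such that the following holds for all large $N$. Outside a set of $\mu\times\PP$-measure at most $2^{-\eta N}$, for every $0\leq m\leq b$,
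\[
I(\cC_0\mid\cC_m)\geq\eps b\quad\Longrightarrow\quad U(m)\geq(k-\eps)n.
\]
\end{theorem}

We begin with the geometry of the cells. Two partitions are called \emph{equivalent} if every cell of either of them meets $O(1)$ cells of the other.

\begin{lemma}\label{lcells}
There is a constant $K\geq1$ such that the following statements hold.
\begin{enumerate}
\item For $m'\leq m$, the partition $\cC_{m'}(t)$ refines $\cC_m(t)$ and splits each cell into at most $2^{K(m-m')}$ parts. The partition $\cC_b(t)$ refines $\cX_b(t)$ and is equivalent to it. The cells of $\cC_0(t)$ have diameter $\lesssim2^{-b}$.
\item Let $z,w$ lie in one cell of $\cC_m(t)$, and put $G(u)=2^b(f_z-f_w)(t+2^{-m}u)$. For $|u|\leq1/c_0$ in the domain of $G$ we have $|D^iG(u)|\lesssim1$ for $i\leq\ell$, and $|D^{\ell+1}G(u)|\lesssim2^{-m}$. Moreover, for every unit vector $v\in\R^k$,
\begin{equation}\label{edirection}
\sum_{i=1}^\ell|D^iG(0)|\lesssim\sum_{i=1}^\ell|D^i(v\cdot G)(0)|+2^{-m}.
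\end{equation}
\item Let $n'\leq m\leq b$, $J\in\cJ_m$ and $t\in\tau(J)$. Then $\cC_{m'}(t)$ and $\cC_{m'}(t_J)$ are equivalent for all $m'\leq m$, and so are $\cC_{m-n'}(t)\vee\cX_N(t)$ and $\cC_{m-n'}(t_J)\vee\cX_N(t_J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z,w$ lie in one cell of $\cC_m(t)$ and let $g=f_z-f_w$. Then $|D^ig(t)|\lesssim2^{im-b}$ for $i\leq\ell$, so condition \eqref{c2} gives $|z-w|\lesssim2^{\ell m-b}$. For $m=0$ this is the last claim of (1). The other claims of (1) follow from the definitions and from the boundedness of the derivatives.

By condition \eqref{c1}, $|D^{\ell+1}g|\lesssim2^{\ell m-b}$ on $\Omega$, that is, $|D^{\ell+1}G|\lesssim2^{-m}$. Taylor's formula gives the other bounds in (2). Inequality \eqref{edirection} is trivial if $k=1$. If $\ell=1$, then conditions \eqref{c1} and \eqref{c2} give $|Dg(t)|\lesssim2^{-b}+|D(v\cdot g)(t)|$, and we multiply by $2^{b-m}$.

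To prove (3), let $t,t'\in\tau(J)$. If $z,w$ lie in one cell of $\cC_{m'}(t)$, then (2) shows that $|D^ig(t')|\lesssim2^{im'-b}$ for $i\leq\ell$. So this cell meets $O(1)$ cells of $\cC_{m'}(t')$. When $m'=m-n'$, the bound for the first derivative also gives
\begin{equation}\label eshift
|g(t')-g(t)|\lesssim2^{-m}2^{m-n'-b}=2^{-b-n'}\leq2^{-N}.
\end{equation}
This proves the last assertion.
\end{proof}

The next proposition says that averaging over the parameter removes a definite power from the high frequencies, as soon as the fibre is not concentrated. It is a relative of the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}. Given $\rho\in(0,1/2]$, we put
\[
q=\Big\lfloor\frac{\rho n}{6\ell}\Big\rfloor,\qquad V(m)=I(\cC_{m-q}\mid\cC_m).
\]
For $n'\leq m\leq b$ and $J\in\cJ_m$, let $\Gamma_J(\alpha,\beta)$ be the set of $z\in Z$ for which
\begin{equation}\label{egamma}
V(m)\geq\beta n\quad\text{and}\quad U(m-n')\geq\alpha n,
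\end{equation}
when the partitions are taken at $t_J$.

\begin{prop}\label{psmooth}
For every $\rho\in(0,1/2]$ and $\beta>0$ there is $c\in(0,1]$, independent of $h$, such that the following holds for all large $n$. Let $\alpha\leq k$, $n'\leq m\leq b$ and $J\in\cJ_m$. Let $P$ be a cell of $\cC_m(t_J)$ of positive measure, and let $\Gamma\subseteq P\cap\Gamma_J(\alpha,\beta)$ be a Borel set. Denote by $\sigma_t$ the image of $\mu|_\Gamma/\mu(P)$ under $z\mapsto2^bf_z(t)$. Then
\[
\EE\Big[\int_{2^{\rho n}\leq|\xi|\leq2^{n+1}}|\widehat{\sigma_\tau}(\xi)|^2d\xi\ \Big|\ J\Big]\lesssim2^{(k-\alpha-c)n}.
\]
\end{prop}

\begin{proof}
Let $P_i$ be the cells of $\cC_{m-n'}(t_J)$ that meet $\Gamma$ in a set of positive measure. Choose $z_i\in P_i\cap\Gamma$ and put $w_i=\mu(P_i)/\mu(P)$, so that $\sum_iw_i\leq1$. Write $t=t_J+2^{-m}u$. Conditioned on $J$, the variable $u$ has law $\nu^J$. Define
\[
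G_i(u)=2^b\big(f_{z_i}(t)-f_{z_i}(t_J)\big).
\]
By the first estimate in \eqref{eshift}, for $z\in P_i$ we have $2^bf_z(t)=2^bf_z(t_J)+G_i(u)+O(2^{-n'})$. Hence, for $|\xi|\leq2^{n+1}$,
\[
\widehat{\sigma_t}(\xi)=\sum_ia_i(\xi)e^{-2\pi\sqrt{-1}\,\xi\cdot G_i(u)}+O(2^{-kn}),
\]
where $a_i$ is the Fourier transform of the image of $\mu|_{\Gamma\cap P_i}/\mu(P)$ under $z\mapsto2^bf_z(t_J)$. The error term contributes $O(2^{-kn})$ to the integral, which is admissible because $\alpha\leq k$ and $c\leq1$. By \eqref{egamma}, the last measure gives mass at most $2^{-\alpha n}w_i$ to each dyadic cube of side $2^{-n}$. So \eqref{eenergy} yields
\begin{equation}\label{epieces}
\sum_i\frac1{w_i}\int_{|\xi|\leq2^{n+1}}|a_i(\xi)|^2d\xi\lesssim2^{(k-\alpha)n}.
\end{equation}

Fix $\xi=Tv$ with $|v|=1$ and $2^{\rho n}\leq T\leq2^{n+1}$. Put
\[
\varphi_{ij}=v\cdot(G_i-G_j),\qquad M_{ij}=\Big|\int e^{-2\pi\sqrt{-1}\,T\varphi_{ij}(u)}d\nu^J(u)\Big|.
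\]
Since $2|a_ia_j|\leq|a_i|^2w_j/w_i+|a_j|^2w_i/w_j$, we have
\[
\int\Big|\sum_ia_ie^{-2\pi\sqrt{-1}\,\xi\cdot G_i}\Big|^2d\nu^J\leq\Big(\max_i\sum_jw_jM_{ij}\Big)\sum_i\frac{|a_i|^2}{w_i}.
\]
In view of \eqref{epieces}, it is enough to prove that
\begin{equation}\label{eschur}
\sum_jw_jM_{ij}\lesssim2^{-cn}\quad\text{for every }i.
\end{equation}

We linearise the phase. Choose $j_0$ with $2^{-j_0}\approx T^{-2/3}$. For the atoms $J'\in\cJ_{m+j_0}$ contained in $J$, let
\[
u_{J'}=2^m(t_{J'}-t_J),\qquad\eta_{ij}^{J'}=T2^{-j_0}\nabla\varphi_{ij}(u_{J'}).
\]
By Lemma~\ref{lcells}(2), the first two derivatives of $\varphi_{ij}$ are bounded. Therefore $|\eta_{ij}^{J'}|\lesssim T^{1/3}$ and
\[
M_{ij}\leq\sum_{J'}\PP(J'\mid J)\,\big|\widehat{\nu^{J'}}(\eta_{ij}^{J'})\big|+O(T^{-1/3}).
\]
Let $\eps_0\in(0,1)$. By Lemma~\ref{lflat}, $|\widehat{\nu^{J'}}(\eta_{ij}^{J'})|\lesssim T^{-\kappa/3}$ unless $\eta_{ij}^{J'}$ lies in one of $O(T^{\eps_0})$ unit cubes, which depend only on $J'$ and $T$. We have $\eta_{ij}^{J'}-\eta_{ij'}^{J'}=\eta_{j'j}^{J'}$. So the indices $j$ for which $\eta_{ij}^{J'}$ lies in a given unit cube have total weight at most $s_{J'}^{1/2}$, where
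\[
s_{J'}=\sum\big\{w_jw_{j'}:|\eta_{jj'}^{J'}|\leq\sqrt p\,\big\}.
\]
If $|\eta_{jj'}^{J'}|\leq\sqrt p$, then $|\nabla\varphi_{jj'}|\leq CT^{-1/3}$ at all points $u$ that come from $J'$. Consequently, by the Cauchy--Schwarz inequality,
\begin{equation}\label{ethree}
\sum_jw_jM_{ij}\lesssim T^{-1/3}+T^{-\kappa/3}+T^{\eps_0}\Big(\sum_{j,j'}w_jw_{j'}\,\nu^J\{|\nabla\varphi_{jj'}|\leq CT^{-1/3}\}\Big)^{1/2}.
\end{equation}

We split the last sum according to the size of
\[
\Delta_{jj'}=\sum_{r=1}^{\ell}|D^r(G_j-G_{j'})(0)|.
\]
If $\Delta_{jj'}\leq2^{-\ell q}$ and $j$ is given, then $P_{j'}$ is contained in one of $O(1)$ cells of $\cC_{m-q}(t_J)$. These cells meet $\Gamma$, so by \eqref{egamma} each has measure at most $2^{-\beta n}\mu(P)$. Thus such pairs have total weight $\lesssim2^{-\beta n}$.

Suppose that $\Delta_{jj'}>2^{-\ell q}$. Recall that $\ell q\leq\rho n/6$ and $m\geq2n$. By Lemma~\ref{lcells}(2), and in particular by \eqref{edirection}, some partial derivative of $\varphi_{jj'}$ differs by $O(2^{-m})$ from a polynomial of degree less than $\ell$ and of norm $\gtrsim2^{-\ell q}$. Since $2^{-m}\lesssim T^{-1/3}$, Lemma~\ref{lsublevel} gives
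\[
\nu^J\{|\nabla\varphi_{jj'}|\leq CT^{-1/3}\}\lesssim(T^{-1/3}2^{\ell q})^{c_1}\leq2^{-c_1\rho n/6}.
\]
We choose $\eps_0=\frac14\min\{1,\beta,c_1\rho/6\}$. Then \eqref{ethree} implies \eqref{eschur} with $c=\min\{\rho/3,\kappa\rho/3,\eps_0\}$.
\end{proof}

It is convenient to discard all the exceptional sets of Lemma~\ref{linfo} at once. Let $\theta>0$ be small and put $\lambda=\theta n$. For $\omega\in\Sigma$, consider the partitions $\cX_b(t)$, $\cX_N(t)$ and $\cC_m(t)$, where $t=\tau(\omega)$ or $t=t_J$ for an atom $J\ni\omega$ of generation at most $b$, together with their pairwise joins. We call $(z,\omega)$ \emph{typical} if both inequalities of Lemma~\ref{linfo} hold at $z$ for all choices among these partitions, with the least admissible $M$. The other pairs have measure at most $N^{O(1)}2^{-\theta n}$.

By Lemma~\ref{lcells}(1), for typical pairs and $m'\leq m$,
\begin{equation}\label{etypical}
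0\leq U(m)\leq kn+\lambda,\quad U(m')\leq U(m)+\lambda,\quad I(\cC_{m'}\mid\cC_m)\leq K(m-m')+\lambda.
\end{equation}
By Lemma~\ref{lcells}(3), the quantities $V(m)$ and $U(m-n')$ change by at most $3\lambda$ when $\tau(\omega)$ is replaced by $t_J$, where $\omega\in J\in\cJ_m$. So for typical pairs and $n'\leq m\leq b$,
\begin{equation}\label{estable}
V(m)\geq\beta n,\ \ U(m-n')\geq\alpha n\quad\Longrightarrow\quad z\in\Gamma_J(\alpha-3\theta,\beta-3\theta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{tfibre}]
Put $\rho=\eps/(4k)$ and $\beta=\eps\rho/(48\ell)$, so that $\beta n\leq\eps q/4$ for large $n$. Let $c$ be given by Proposition~\ref{psmooth} for $\rho$ and $\beta/2$, and put $\delta=\min\{c/4,\eps/12\}$. We take $h$ small in terms of these constants, and $\theta\leq\min\{\beta,\delta\}/6$.

Let $(z,\omega)$ be a typical pair for which the statement fails. Thus, for some $m_1$,
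\[
I(\cC_0\mid\cC_{m_1})\geq\eps b\quad\text{and}\quad U(m_1)<(k-\eps)n.
\]
We first find a scale at which the fibre carries information that is almost independent of the next digits of the projection.

Consider the integers $m=m_1,m_1-q,m_1-2q,\dots$ that are at least $n'$. The sum of $V(m)$ over them telescopes. By \eqref{etypical}, it is at least $\eps b-Kn'-\lambda\geq2\eps b/3$. The terms smaller than $\beta n$ contribute at most $(b/q+1)\eps q/4\leq\eps b/3$, and every term is at most $Kq+\lambda\leq2Kq$. So $V(m)\geq\beta n$ for at least $\eps b/(6Kq)$ of these $m$. Among them we can select $N_0\geq\eps b/(12Kn')$ values with mutual distances at least $n'$. The corresponding intervals $[m-n',m]$ do not overlap, so \eqref{etypical} gives
\[
\sum_{\text{selected }m}\big(U(m)-U(m-n')\big)\leq kn+N_0\lambda.
\]
Since $N_0\gtrsim1/h$ and $h$ is small, one of the terms is at most $\delta n$. For this $m$, let $\alpha$ be the largest multiple of $\delta$ with $\alpha n\leq U(m-n')$. As $U(m-n')\leq U(m_1)+\lambda$, we have $0\leq\alpha\leq k-\eps/2$. Moreover,
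\begin{equation}\label{eselected}
V(m)\geq\beta n,\qquad U(m-n')\geq\alpha n,\qquad U(m)\leq(\alpha+2\delta)n.
\end{equation}

There are $O(N)$ possible pairs $(m,\alpha)$. Fix one, and let $B$ be the set of typical $(z,\omega)$ satisfying \eqref{eselected}. It suffices to show that $(\mu\times\PP)(B)\lesssim2^{-\delta n/2}$.

Fix $J\in\cJ_m$ and a cell $P$ of $\cC_m(t_J)$ of positive measure. Let $\Gamma=P\cap\Gamma_J(\alpha-\delta,\beta/2)$, and let $\sigma_t$ be as in Proposition~\ref{psmooth}. For $\omega\in J$ put
\[
B_\omega=\{z\in P:(z,\omega)\in B\},\qquad x(\omega)=\mu(B_\omega)/\mu(P).
\]
By \eqref{estable}, $B_\omega\subseteq\Gamma$. Let $t=\tau(\omega)$. By Lemma~\ref{lcells}(3), $P$ meets $O(1)$ cells of $\cC_m(t)$. Within each of them, the last inequality in \eqref{eselected} shows that $B_\omega$ meets at most $2^{(\alpha+2\delta)n}$ cells of $\cX_N(t)$. Hence $\sigma_t$ gives mass at least $x(\omega)$ to a union of $O(2^{(\alpha+2\delta)n})$ dyadic cubes of side $2^{-n}$. By \eqref{eenergy} and the Cauchy--Schwarz inequality,
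\[
\int_{|\xi|\leq2^{n+1}}|\widehat{\sigma_t}(\xi)|^2d\xi\gtrsim x(\omega)^2\,2^{(k-\alpha-2\delta)n}.
\]
The frequencies $|\xi|\leq2^{\rho n}$ contribute $O(2^{\eps n/4})$ to this integral. By Proposition~\ref{psmooth}, the others contribute $O(2^{(k-\alpha+\delta-c)n})$ on average over $J$. Since $k-\alpha\geq\eps/2$, we conclude that
\[
\EE[x^2\mid J]\lesssim2^{(2\delta-\eps/4)n}+2^{(3\delta-c)n}\lesssim2^{-\delta n}.
\]
Thus $\EE[x\mid J]\lesssim2^{-\delta n/2}$. Summing over $P$ and $J$ with the weights $\mu(P)\PP(J)$ completes the proof.
\end{proof}

\section{Proof of the main theorems}

We now deduce the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{tmain}]
The upper bound in \eqref{edim} holds because $\Pi_t$ is Lipschitz. Let $0<s<\dim_HE$. By Frostman's lemma \cite{M}, $E$ carries a compactly supported probability measure $\mu$ with $\mu(B(z,r))\lesssim r^s$. It suffices to show that, for $\nu$-almost every $t$, the measure $\Pi_t\mu$ has dimension at least $\min\{k,s\}$, and is absolutely continuous if $s>k$. By Lemma~\ref{lcells}(1),
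\begin{equation}\label{efrostman}
I(\cC_0)\geq sb-O(1).
\end{equation}

\emph{The dimension.} Fix a small $\eps>0$, take $h\leq\eps$ as in Theorem~\ref{tfibre}, and let $\theta\leq\eps/2$. By the Borel--Cantelli lemma, for almost every $(z,\omega)$ and all large $N$, the pair is typical and satisfies the conclusion of Theorem~\ref{tfibre}. Fix such a pair and write $y_j=I(\cX_j)$. This sequence is non-negative and non-decreasing.

If $I(\cC_0\mid\cC_b)<\eps b$, then \eqref{efrostman} and the equivalence of $\cC_b$ and $\cX_b$ give $y_N\geq y_b\geq(s-2\eps)b$. Otherwise, Lemma~\ref{linfo}(2) and Theorem~\ref{tfibre} give
\[
y_N-y_b=I(\cX_N\mid\cX_b)\geq U(b)-\lambda\geq(k-2\eps)n.
\]
Put $s'=(1-\eps)(\min\{k,s\}-2\eps)$. In the first case $y_N\geq s'N$, and in the second $y_N-s'N\geq y_b-s'b$. By induction on $N$, the sequence $y_N-s'N$ is bounded below.

Letting $\eps\to0$ along a sequence and using Fubini's theorem, we find that for $\nu$-almost every $t$ the lower dyadic local dimension of $\Pi_t\mu$ is at least $\min\{k,s\}$ almost everywhere. The mass distribution principle now gives \eqref{edim}.

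\emph{The absolute continuity.} Suppose that $s>k$, and put
\[
s_0=\frac{s-k}4,\qquad\rho=\frac12,\qquad\beta=\frac{s_0}{100\ell}.
\]
Let $c$ be given by Proposition~\ref{psmooth} for $\rho$ and $\beta$, and only then fix $\eps=\min\{s_0,c/6\}$. Take $h$ small, and $\theta\leq\min\{\beta,\eps\}/3$.

Let $(z,\omega)$ be typical and satisfy the conclusion of Theorem~\ref{tfibre}. The partition $\cC_b$ has $O(2^{kb})$ cells, so we may also assume that $I(\cC_b)\leq kb+\lambda+O(1)$. Altogether we have excluded a set of measure at most $2^{-\eta'N}$, for some $\eta'>0$. By \eqref{efrostman}, $I(\cC_0\mid\cC_b)\geq3s_0b$.

Let $m_1$ be the least integer with $I(\cC_0\mid\cC_{m_1})\geq\eps b$. By Theorem~\ref{tfibre} and \eqref{etypical},
\[
U(m)\geq(k-2\eps)n\quad\text{for all }m_1\leq m\leq b.
\]
Consider the integers $m=b,b-q,b-2q,\dots$ that are at least $m_1+n'$. By the minimality of $m_1$ and \eqref{etypical}, the sum of $V(m)$ over them is at least
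\[
3s_0b-\eps b-Kn'-\lambda\geq s_0b.
\]
It has at most $2b/q$ terms, so one of them is at least $s_0q/2\geq2\beta n$. For this $m$, \eqref{estable} shows that $z$ belongs to $\Gamma_{J}(k-3\eps,\beta)$, where $\omega\in J\in\cJ_m$.

For $n'\leq m\leq b$ and $J\in\cJ_m$, let $\Gamma'_J$ be the set $\Gamma_J(k-3\eps,\beta)$ with the corresponding sets of the ancestors of $J$ of generations $n',\dots,m-1$ removed. It depends only on $J$. Writing $J_m(\omega)$ for the atom of $\cJ_m$ containing $\omega$, we have shown that
\begin{equation}\label{edecomp}
\mu=\sum_{m=n'}^{b}\mu|_{\Gamma'_{J_m(\omega)}}+\mu_\omega,\qquad\EE\,\mu_\omega(Z)\leq2^{-\eta'N}.
\end{equation}

Let $\chi$ be a smooth function on $\R^k$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Define $\psi_j$ by $\widehat{\psi_j}(\xi)=\chi(2^{-j}\xi)-\chi(2^{1-j}\xi)$. Fix $m$, $J\in\cJ_m$ and a cell $P$ of $\cC_m(t_J)$ of positive measure, and let $\sigma_t$ be as in Proposition~\ref{psmooth} with $\Gamma=\Gamma'_J\cap P$. A change of scale gives
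\[
\|\psi_N*\Pi_t(\mu|_\Gamma)\|_1=\mu(P)\|\psi_n*\sigma_t\|_1.
\]
By Lemma~\ref{lcells}(2), for $t\in\tau(J)$ the measure $\sigma_t$ is supported in a ball of radius $O(1)$. Since $\psi_n$ decays rapidly, $\|\psi_n*\sigma_t\|_1\lesssim\|\psi_n*\sigma_t\|_2+2^{-n}$. By Plancherel's theorem and Proposition~\ref{psmooth},
\[
\EE\big[\|\psi_n*\sigma_\tau\|_1\mid J\big]\lesssim2^{(3\eps-c)n/2}+2^{-n}\lesssim2^{-cn/4}.
\]
We sum over $P$, $J$ and $m$. The norms $\|\psi_N\|_1$ are bounded, so \eqref{edecomp} yields
\[
\int\|\psi_N*\Pi_t\mu\|_1\,d\nu(t)\lesssim N2^{-c\lfloor hN\rfloor/4}+2^{-\eta'N}.
\]
This is summable in $N$. Hence for $\nu$-almost every $t$ the Littlewood--Paley series of $\Pi_t\mu$ converges in $L^1$, and $\Pi_t\mu$ is absolutely continuous. This proves \eqref{emeas}.
\end{proof}

In the remaining proofs we may assume that $E$ is bounded, by the countable stability of Hausdorff dimension, and take for $Z$ a closed ball containing it. The law of $\tau$ conditioned on an atom is again uniformly non-flat. So, by treating the atoms of a fixed large generation separately, we may also assume that $\nu$ is supported in a ball $\Omega$ whose closure lies in the domain of $\gamma$.

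\begin{proof}[Proof of Theorem~\ref{tlinear}]
For the first part, let $f_z(t)=\gamma(t)\cdot z$. By compactness, there is $\ell\geq1$ such that the derivatives of $\gamma$ of orders $0,\dots,\ell$ span $\R^d$ at every point of $\overline\Omega$. A second use of compactness gives condition \eqref{c2}, and condition \eqref{c1} is clear. So Theorem~\ref{tmain} applies with $k=1$.

For the second part, write $z=(x,y)\in\R^k\times\R^{d-k}$ and let $f_z(t)=x+ty$. The map $z\mapsto f_z(t)$ has the same kernel as $P_{V_t}$, so the two images of $E$ are linearly equivalent. If $z-w=(x,y)$ and $g=f_z-f_w$, then $|D(v\cdot g)|=|y|$ for every unit vector $v$, and $|x|\lesssim|g(t)|+|y|$. So Theorem~\ref{tmain} applies with $\ell=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tdistance}]
The first case is the second with $\gamma$ equal to the identity. By Lemma~\ref{lexamples}, $F'$ carries a uniformly non-flat measure $\nu$. Let
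\[
f_z(t)=|z|^2-2z\cdot\gamma(t)=|z-\gamma(t)|^2-|\gamma(t)|^2.
\]
Condition \eqref{c1} is clear. For $i\geq1$ we have $D^i(f_z-f_w)=-2D^i\big((z-w)\cdot\gamma\big)$. The map $\gamma$ is analytic and its image lies in no affine hyperplane, so at every point its derivatives of positive order span $\R^d$. By compactness, condition \eqref{c2} holds on $\Omega$ for some $\ell$.

The set $\Pi_tE$ is a translate of the set of squares of the elements of $D_{\gamma(t)}(E)$. Squaring preserves Hausdorff dimension and Lebesgue null sets on $[0,\infty)$. Hence, by Theorem~\ref{tmain}, the point $x=\gamma(t)$ has the required properties for $\nu$-almost every $t$.
\end{proof}

\begin{remark}
The threshold $1$ in Theorem~\ref{tdistance} is sharp. Indeed, if $E$ is a subset of a line with dimension $1$ and length zero, then every $D_x(E)$ has length zero. By the examples in \cite{F85}, the assumption on the pins cannot be dropped. Likewise, Theorem~\ref{tlinear} shows that the exceptional sets of \cite{KM,F82}, although they may have dimension close to $1$, contain no uniformly perfect compact set.
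\end{remark}

\begin{remark}
We have not treated the case in which both $k$ and $\ell$ are larger than $1$. The restriction enters only through \eqref{edirection}. In particular, Theorem~\ref{tmain} does not cover the projections onto higher-dimensional osculating spaces considered in \cite{GGW}. We expect that these also satisfy Marstrand's theorem for uniformly non-flat measures.
\end{remark}

\end{document}
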